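\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\II}{{\mathrm{II}}}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
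\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\title{Smooth isometric embeddings\\ of Riemannian tori and balls\\ in the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For $n\geq30$, every smooth metric on the $n$-torus, or on a compact connected parallelizable $n$-manifold with non-empty boundary, is induced by a smooth embedding into $\R^{n(n+1)/2}$. This dimension is optimal.
\end{abstract}

\section{Introduction, main theorem and conventions.}
Let $M$ be a compact manifold of dimension $n$ and set $s_n=n(n+1)/2$. The metric inducing operator $\cD_{M,q}$ sends a smooth map $f:M\to\R^q$ to the pull-back of the Euclidean metric. The isometric immersions of $(M,g)$ are thus the solutions of
\begin{equation}\label{eq:iso}
\cD_{M,q}(f)=g,
\end{equation}
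a system of $s_n$ equations in $q$ unknowns. A map $f$ is {\em strictly short} if $g-\cD_{M,q}(f)$ is positive definite.

For $q<s_n$ and generic $g$, system (\ref{eq:iso}) has no smooth solution, even locally~\cite{GR70}. For $q=s_n$, the {\em Janet dimension}, it has local solutions when $g$ is analytic~\cite{Jan26,Car27}. The global smooth theory rests on Nash's theorem~\cite{Nas56} that $\cD_{M,q}$ is open over free maps, which exist only for $q\geq s_n+n$. After the work of Gromov~\cite{Gro86} and G\"unther~\cite{Gun91}, it gives isometric embeddings of every $(M,g)$ for $q=\max\{s_n+2n,s_n+n+5\}$, and for $q=s_n+n+5$ if $M$ has a free embedding in that dimension. Gromov proposed that one spare unknown should be enough (see~\cite{Gro17} and, for a stronger form of the second part, \cite[3.A]{Gro22}):
\begin{conjecture*}
Let $q\geq s_n+1$. Then $\cD_{M,q}$ is open near a generic map, and every strictly short map $M\to\R^q$ is a uniform limit of smooth isometric immersions.
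\end{conjecture*}
D'Ambra and Loi~\cite{DL07} obtained openness over some non-free maps $\R^2\to\R^4$. De Leo~\cite{DeL17} obtained it over the generic maps of full 2-rank, those whose first and second derivatives span $\R^q$, for $q\geq s_n+n-\sqrt{n/2}+1/2$. In both papers the linearization of $\cD_{M,q}$ is inverted by a partial differential operator (PDO), which is possible because it is underdetermined.

In the determined case $q=s_n$, $n\geq3$, the smooth existence theorems we know of are local. They include those of Bryant, Griffiths and Yang~\cite{BGY83} and of Nakamura and Maeda~\cite{NM89} in low dimension, and Long's recent theorem~\cite{Lon26} for all metrics in dimension four. The local problem for $n\geq5$ is treated in a preprint of Yang and Wang~\cite{YW26}, which we know only through its description in~\cite{Lon26}. In this article we solve the determined problem globally, one dimension below the range of the conjecture (the precise statements are Corollary~\ref{cor:open} and Theorem~\ref{thm:main}):
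\begin{theorem*}
Let $n\geq30$, and let $M$ be the torus $\bT^n$ or a compact connected parallelizable $n$-manifold with non-empty boundary. Every $C^\infty$ metric on $M$ is induced by a $C^\infty$ embedding $M\to\R^{s_n}$. Such embeddings approximate uniformly every strictly short map, and they can be taken in an open subset of $C^\infty(M,\R^{s_n})$ over which $\cD_{M,s_n}$ is open.
\end{theorem*}
The dimension $s_n$ cannot be lowered. For $n=2$ the statement fails for flat tori, and according to~\cite{OAI26} it fails even locally. Our argument does not cover closed manifolds other than tori (see Remark~\ref{rm:end}).

We replace the missing unknown by a quadratic effect. At certain covectors where its symbol has corank two, the linearized system is solved to any order by wave packets that do not propagate. Their amplitudes can be prescribed, and their squares act as additional unknown functions. This leads to a perturbation theorem (Sections~\ref{sec:comp}--\ref{sec:open}). We then build a periodic model with enough such covectors (Section~\ref{sec:model}) and graft it, at a small scale, on an almost isometric embedding (Section~\ref{sec:main}).

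Several ingredients come from earlier work. The reduction to an $n\times n$ system is that of~\cite{BGY83}; for the singularities of its characteristic variety see~\cite{HK12}. Gaussian approximate solutions go back to H\"ormander~\cite{Hor60}, and the use of harmonic oscillators at symplectic double characteristics is classical~\cite{BdM74,CdV04}. Absorbing errors into amplitudes is K\"all\'en's device~\cite{Kal78}, and giving waves disjoint supports is the idea behind Mikado flows~\cite{DS17}. The model is made of Nash twists~\cite{Nas54}, nested so that each costs one dimension, like the bendings in~\cite[2.B]{Gro22}. Flat second fundamental forms spanned by squares also occur in~\cite[Prop.~4.4]{YW26}. The grafting follows~\cite[1.E--1.H]{Gro22}.

From now on $q=s_n$, all maps are smooth, and $\cD(u)=du^Tdu$ for a map $u$ into any Euclidean space. We work on {\em translation manifolds}, namely manifolds without boundary with an atlas whose transition maps are translations, and identify tensors with their components. The $C^k$ norm is $\|\cdot\|_k$. The Euclidean space of symmetric $n\times n$ matrices is $\Sym$, the symmetric part of a matrix is denoted by $\sym$, and $\xi\odot h=\sym(\xi\otimes h)$, $\xi^2=\xi\odot\xi$. For a positive number or function $A$, the notation $F=O_\lambda(A)$ means that $|\partial^\alpha F|\leq C_\alpha A\lambda^{|\alpha|}$ for {\em every} multi-index $\alpha$, with $C_\alpha$ independent of the large parameter $\lambda$.

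\section{The compatibility PDO $\cP_f$ and its Gaussian covectors}\label{sec:comp}
Let $f$ be an immersion into $\R^q$ of full 2-rank. At each point define linear maps
$$
T_f=df\,(df^Tdf)^{-1},\qquad \Gamma_fh=\partial^2f\cdot T_fh,\qquad \II_fv=\partial^2f\cdot v^\perp,
$$
where $h\in\R^n$ and $v^\perp$ is the normal component of $v\in\R^q$. The map $\II_f$ is injective on the normal space, so its image $\cH_f\subset\Sym$ has codimension $n$. Let $\Pi_f$ be the orthogonal projection on $\cH_f$, and let $\II_f^+$ be the pseudo-inverse of $\II_f$: it takes normal values and $\II_f\II_f^+=\Pi_f$.

We will meet maps for which $\II_f^+$ is very large. We therefore attach to $f$ a number $\epsilon\in(0,1]$, set $B_f=\epsilon\,\II_f^+$, and call $\fa_f=(df,T_f,\Pi_f,B_f)$ the {\em coefficients} of $f$. All estimates in Sections~\ref{sec:comp}--\ref{sec:open} are uniform in $\epsilon$. For $V=(h,s)$, with values in $\R^n\oplus\Sym$, put
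$$
f_V=f+\epsilon^2T_fh+\epsilon B_fs,\qquad \Phi_f(V)=\epsilon^{-2}\big(\cD(f_V)-\cD(f)\big).
$$
The same $\epsilon$ is attached to $f_V$. The product rule gives, as in~\cite{Nas56},
\begin{equation}\label{eq:Phi}
\Phi_f(V)=2(\sym\partial h-\Gamma_fh-\Pi_fs)+\cD(\epsilon T_fh+B_fs).
\end{equation}

\begin{lemma}\label{lem:base}
Given $C_0$ there is $\eta_0>0$ such that, if $\|\fa_f\|_2\leq C_0$ and $\|V\|_2\leq\eta_0$, then $f_V$ is an immersion of full 2-rank and
$$
\Phi_f(V+\mathsf GW)=\Phi_f(V)+\Phi_{f_V}(W)\quad\hbox{for all }W.
$$
Here the matrix $\mathsf G$ and the coefficients $\fa_{f_V}$ are smooth functions of $(\epsilon,j^2\fa_f,j^2V)$, whose derivatives of each order are bounded in terms of $C_0$.
\end{lemma}
\begin{proof}
Drop the index $f$ and mark with a prime the objects of $f_V=f+\epsilon(\epsilon Th+Bs)$. The quotients $\epsilon^{-1}(df'-df)$, $\epsilon^{-1}(T'-T)$ and $\epsilon^{-1}(\II'-\II)$ are functions of the stated kind that vanish with $j^2V$. Hence
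$$
Y=\II'\,\II^+=\Pi+\epsilon^{-1}(\II'-\II)B
$$
is injective on $\cH$ for small $\eta_0$, and it vanishes on $\cH^\perp$. So $\II'$ has rank $q-n$ and the same image as $Y$. With $Y^+=(Y^TY+1-\Pi)^{-1}Y^T$ we get $\Pi'=YY^+$ and $B'=(1-T'df'^T)BY^+$.

Every $v\in\R^q$ equals $T(df^Tv)+\II^+(\II v)$. For $W=(h',s')$ take $v=T'h'+(\II')^+s'$ and define $\mathsf GW=(df^Tv,\II v)$, so that $(f_V)_W=f_{V+\mathsf GW}$. The matrix $\mathsf G$ is of the stated kind because $df^T(\II')^+=\epsilon^{-1}(df-df')^TB'$ and $\II\,(\II')^+=\Pi'+\epsilon^{-1}(\II-\II')B'$.
\end{proof}

In the linear part of (\ref{eq:Phi}), the unknown $s$ controls the $\cH_f$-component algebraically. What remains is the {\em compatibility PDO}
$$
\cP_fh=(1-\Pi_f)(\sym\partial h-\Gamma_fh),
$$
which has $n$ equations and $n$ unknowns. For any field $\Pi$ of orthogonal projections on subspaces $\cH\subset\Sym$ of codimension $n$, the corresponding symbol is
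$$
\sigma(x,\xi):\R^n\to\cH_x^\perp,\qquad \sigma(x,\xi)h=(1-\Pi(x))(\xi\odot h).
$$

Suppose that $\sigma(x,\xi)$ has corank two. The differential of $\sigma$ at $(x,\xi)$, restricted to the kernel and projected to the cokernel, becomes after a choice of bases a $2\times2$ matrix $p=(p_{ab})$ of real linear forms in $(X,\Xi)\in\R^{2n}$. Rows correspond to the cokernel and columns to the kernel. Changing the bases, multiplying $\sigma$ on either side by an invertible matrix function, or adding an invertible diagonal block only replaces $p$ by $GpH$, with $G,H\in GL_2(\R)$.

Let $\{p,p'\}=\partial_\Xi p\cdot\partial_Xp'-\partial_Xp\cdot\partial_\Xi p'$, and let $\mathsf e$ be the skew $2\times2$ matrix with $\mathsf e_{12}=1$. There are unique symmetric matrices $\mathsf r,\mathsf c$ such that
$$
\{p_{ab},p_{a'b'}\}=\mathsf r_{aa'}\mathsf e_{bb'}+\mathsf e_{aa'}\mathsf c_{bb'}.
$$
Under $p\mapsto GpH$ they become $(\det H)\,G\mathsf rG^T$ and $(\det G)\,H^T\mathsf cH$, so their determinants are multiplied by the same positive number.

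By a {\em jet} we mean a triple $(\Pi(x),\partial\Pi(x),B)$, with $B:\Sym\to\R^q$ linear. The jets of a map $f$ are the values of $(\Pi_f,\partial\Pi_f,B_f)$.
\begin{definition}
A covector $\xi\neq0$ is {\em Gaussian} for a given jet if:
\begin{enumerate}
\item[(G1)] $\sigma(x,\xi)$ has corank two and the four forms $p_{ab}(0,\Xi)$ are independent, so that near $\xi$ the covectors at $x$ of corank two form a submanifold $\Sigma_x$ of codimension four;
\item[(G2)] $0<\det\mathsf c<\det\mathsf r$;
\item[(G3)] the function $\rho=(\det\mathsf c/\det\mathsf r)^{1/2}$ on $\Sigma_x$ has non-zero differential at $\xi$;
\item[(G4)] $B(\xi\odot h)\neq0$ for some $h\in\ker\sigma(x,\xi)$.
\end{enumerate}
\end{definition}
\begin{definition}
A jet is {\em supple} if $\sigma(x,\xi)$ is invertible for some $\xi$ and every element of $\cH_x^\perp$ is a non-negative combination of forms $(1-\Pi(x))\xi^2$ with $\xi$ Gaussian. An immersion of full 2-rank is {\em supple} if all its jets are.
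\end{definition}
For a map, (G4) is automatic; it is included for the sake of uniformity in $\epsilon$. Suppleness of $f$ does not depend on $\epsilon$ and is preserved by dilations of source and target.
\begin{remark}
If $f$ is supple, $\cP_f$ has no differential right inverse, since the principal symbol of such an inverse would be annihilated by the generically invertible matrix $\sigma$. Hence the Nash--Gromov implicit function theorem does not apply to supple maps.
\end{remark}

Let $\cS$ be the complex Schwartz space of $\R^n$ and $D=-i\partial_X$.
\begin{lemma}\label{lem:osc}
Let $p$ depend smoothly on a parameter and satisfy (G2), with $\rho$ equal to a fixed quadratic irrational. Locally in the parameter, and after a smooth change of the two bases:
\begin{enumerate}
\item $p(lX,D):\cS^2\to\cS^2$ has a continuous right inverse for each integer $l\geq1$;
\item $p(X,D)$ annihilates $(\Omega,-i\Omega)^T$ for some $\Omega\in\cS$ of $L^2$ norm one.
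\end{enumerate}
The inverses and $\Omega$ depend smoothly on the parameter.
\end{lemma}
\begin{proof}
A dilation conjugates $p(lX,D)$ to $\sqrt l\,p(X,D)$, so we take $l=1$. The matrices $\mathsf r,\mathsf c$ are definite, and $G=|\mathsf r|^{-1/2}$, $H=|\mathsf c|^{-1/2}$ make them scalar. After reflections and a rescaling, $\mathsf r=1$ and $\mathsf c=\rho$. Regard the $p_{ab}$ as operators, so that $[p,p']=-i\{p,p'\}$, and set $Z_a=p_{a1}-ip_{a2}$, $Z_\pm=Z_1\mp iZ_2$. Then
$$
[Z_\pm,Z_\pm^*]=4(1\pm\rho),\qquad [Z_+,Z_-]=[Z_+,Z_-^*]=0,
$$
$$
\begin{pmatrix}1&-i\\1&i\end{pmatrix}p\begin{pmatrix}1&1\\-i&i\end{pmatrix}
=\begin{pmatrix}Z_+&Z_-^*\\Z_-&Z_+^*\end{pmatrix}.
$$
By these relations, a linear symplectic change of variables, smooth in the parameter, brings $Z_+$ to $\sqrt{2(1+\rho)}\,(X_1+\partial_1)$ and $Z_-$ to $\sqrt{2(1-\rho)}\,(X_2+\partial_2)$. Locally it is implemented by a smooth family of unitary automorphisms of $\cS$, through the metaplectic representation~\cite[Ch.~4]{Fol89}. In the new variables nothing depends on the parameter, and $\Omega$ can be taken to be a multiple of $e^{-|X|^2/2}$. Moreover
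$$
\begin{pmatrix}Z_+&Z_-^*\\Z_-&Z_+^*\end{pmatrix}
\begin{pmatrix}Z_+^*&-Z_-^*\\-Z_-&Z_+\end{pmatrix}
=\diag(Z_+Z_+^*-Z_-^*Z_-,\;Z_+^*Z_+-Z_-Z_-^*).
$$
On the Hermite function of index $(j,k)$ in $(X_1,X_2)$, the two entries act as multiplication by $4\big(j-k\pm1+\rho(j+k+1)\big)$. By Liouville's inequality these numbers are at least $C^{-1}(j+k+1)^{-1}$ in absolute value. Since $\cS$ is characterized by the rapid decay of Hermite coefficients, both entries are automorphisms of $\cS$.
\end{proof}

\begin{lemma}\label{lem:choice}
Supple jets form an open set. Near each of them there are Gaussian covectors $\xi_1,\dots,\xi_m$ and numbers $\beta_i>0$, depending smoothly on the jet, such that each $\rho(\xi_i)$ is a constant quadratic irrational, the forms $(1-\Pi)\xi_i^2$ span $\cH^\perp$, and $\sum\beta_i(1-\Pi)\xi_i^2=0$.
\end{lemma}
\begin{proof}
Finitely many Gaussian covectors suffice to generate $\cH^\perp$ as a cone. For a finite family this amounts to spanning $\cH^\perp$ and satisfying a linear relation with positive coefficients, which is an open condition. By (G3) we can move each covector slightly in $\Sigma_x$ and make $\rho$ a quadratic irrational. By (G1) and (G3), the five equations prescribing the corank and the value of $\rho$ have independent differentials in $\xi$, so the implicit function theorem applies.
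\end{proof}

\section{Solvability to any order on small balls}\label{sec:local}
This section is devoted to the following statement.
\begin{proposition}\label{prop:local}
Let $\cK$ be a compact set of supple jets, $0<c\leq1/2$, $N\geq100$ and $K>0$. Let $f$ be defined on a ball $\bB$ of radius $r\in[\lambda^{-1/2},\lambda^{-c}]$, with jets in $\cK$, $\|\fa_f\|_2\leq C_0$ and $\partial\fa_f=O_\lambda(1)$. Let $e=O_\lambda(\lambda^{-N})$ be $\Sym$-valued and supported in $\frac12\bB$. If $\lambda$ is large, there is $V$ with compact support in $\bB$ such that
$$
V=O_{\lambda^{20}}(\lambda^{-N/2}),\qquad \|\Phi_f(V)-e\|_0\leq C\lambda^{-K}.
$$
The constants and the threshold for $\lambda$ depend only on $\cK,c,N,K$ and on the constants in the hypotheses.
\end{proposition}
What matters is that the exponent $20$ does not depend on $K$. We drop the index $f$. Cover $\cK$ by finitely many open sets, each relatively compact in a neighborhood where Lemmas~\ref{lem:choice} and~\ref{lem:osc} apply. For large $\lambda$ all the jets of $f$ lie in one of them, so the objects given by those lemmas become functions on $\bB$ that are $O_\lambda(1)$. Identify $\cH^\perp$ with $\R^n$ by a frame depending smoothly on $\Pi$, so that $\sigma$ is a square matrix. We use the scales
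$$
R=\lambda^{c/(4n^2)},\qquad \nu=\lambda^{10},\qquad \kappa=\nu/R.
$$
The packets will have width $1/\nu$ and frequency $\nu^2$, and will sit on a lattice of spacing about $1/\kappa$. We first choose this lattice so that its frequencies are not characteristic.

\begin{lemma}\label{lem:lattice}
There is a matrix $G$ with $\|G-1\|\leq1/2$ such that $\sigma(x,Gk)^{-1}=O_\lambda(\lambda^{1/4})$ on $\bB$ for all $k\in\bZ^n$ with $0<|k|\leq R^2$.
\end{lemma}
\begin{proof}
Let $x_0$ be the center of $\bB$. The polynomial $G\mapsto\det\sigma(x_0,Gk/|k|)$ has degree $n$, and its maximum modulus on $\{\|G-1\|\leq1/2\}$ is bounded below, by compactness of $\cK$. By the Remez inequality~\cite{BG73}, the subset where its modulus is less than $t$ has measure at most $Ct^{1/n}$. There are at most $CR^{2n}$ vectors $k$, so for some $G$ all these determinants have modulus at least $C^{-1}R^{-2n^2}=C^{-1}\lambda^{-c/2}$. Such a bound persists on $\bB$, where $\Pi$ varies by at most $C\lambda^{-c}$. For the derivatives of $\sigma^{-1}$, note that $\partial\Pi=O_\lambda(1)$ gives $|\sigma^{-1}\partial_x^\alpha\sigma|\leq C_\alpha\lambda^{1/4}\lambda^{|\alpha|-1}$ for $\alpha\neq0$.
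\end{proof}

Let $\bT_G$ be the quotient torus of $\R^n$ whose characters are the $e^{i\theta\cdot Gk}$. Choose in it disjoint balls $\Delta_1,\dots,\Delta_m$ of a fixed small radius, with centers $\theta_i$. For $\theta\in\Delta_i$ we use, besides $(x,\theta)$, the coordinates
$$
y=x-(\theta-\theta_i)/\kappa,\qquad X=R(\theta-\theta_i),\qquad\hbox{so that }x=y+X/\nu.
$$
\begin{definition}
A {\em profile} is a real function $U(x,\theta,\varphi)=\sum_lU_l(x,\theta)e^{il\varphi}$, with $|l|$ bounded independently of $\lambda$, such that for $l\neq0$ the $\theta$-support of $U_l$ is a compact subset of $\bigcup\Delta_i$. Its mean over $(\theta,\varphi)$ at fixed $x$ is $\langle U\rangle$. A {\em weight} is a positive function $A(x)$ with $A=O_\lambda(A)$. We define the following classes of profiles, where the bounds hold for all multi-indices:
\begin{itemize}
\item $U\in\cM(A)$ if $U=U_0$ and $|\partial_x^\alpha\partial_\theta^\beta U|\leq C_{\alpha\beta}A\lambda^{|\alpha|}R^{|\beta|}$;
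\item $U\in\cW(A)$ if $U$ is supported in $\bigcup\Delta_i$ and $|X^\gamma\partial_y^\alpha\partial_X^\beta U_l|\leq C_{\alpha\beta\gamma}A\lambda^{|\alpha|}$;
\item $\cW_0(A)=\{U\in\cW(A):U_0=0\}$ and $\cA(A)=\cM(A)+\cW_0(A)$.
\end{itemize}
\end{definition}
A profile is {\em evaluated} by substituting $\theta=\kappa x$ and, over $\Delta_i$, $\varphi=\nu\,\xi_i(y)\cdot X$. After this substitution $y$ is locally constant. Hence differentiation of the evaluated function corresponds to the operator $\nabla$ on profiles that equals $\partial_x+\kappa\partial_\theta$ outside the balls and
\begin{equation}\label{eq:nabla}
\nabla=\nu\,\partial_X+\nu^2\xi_i(y)\,\partial_\varphi\qquad\hbox{over }\Delta_i.
\end{equation}
In particular $\nabla$ commutes with multiplication by functions of $y$.

The coordinate vector fields are related by $\partial_x=\partial_y$ and $R^{-1}\partial_\theta=\partial_X-\nu^{-1}\partial_y$, and $A(x)$ is comparable with $A(y)$. It follows that $\cW(A)\subset\cA(A)$ and
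$$
\cA(A)\cA(A')\subset\cA(AA'),\quad \cA(A)\cW(A')\subset\cW(AA'),\quad \nabla\cA(A)\subset\cA(\nu^2A).
$$
So the evaluation of an element of $\cA(A)$ is $O_{\nu^2}(A)$.

Functions that satisfy the bounds of $\cW(A)$ for all $X\in\R^n$ will be tacitly multiplied by a fixed cut-off in $\theta$, supported in $\Delta_i$ and equal to $1$ near $\theta_i$. This affects only $|X|\geq R/C$. Since $R$ is a positive power of $\lambda$, the resulting errors are in $\cW(A\lambda^{-j})$ for every $j$. Each passage between $x$ and $y$ shrinks the domain by $C/\kappa$. This happens a bounded number of times, so all profiles remain defined over $\frac34\bB$.

Replace the unknown $s$ by $t=\sym\partial h-\Gamma h-s$. For a profile $W=(h,t)$, formula (\ref{eq:Phi}) then reads
\begin{equation}\label{eq:LN}
\Phi=\cL W+(\cN W)^T\cN W,
\end{equation}
where $\cL W=2\cP h+2\Pi t$, with $\nabla$ in place of $\partial$, and
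$$
\cN W=\nabla\big(\epsilon Th+B(\sym\nabla h-\Gamma h-t)\big).
$$

\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item[(a)] For $F\in\cW_0(A)$ and any $j$ there is $W=(h,t)$ with $h\in\cW_0(A/\nu)$, $t=\frac12\Pi F$ and $\cL W-F\in\cW_0(A\lambda^{-j})$. If $F$ is supported in one ball $\Delta_i$, so is $W$.
\item[(b)] For $F\in\cA(A)$ with $(1-\Pi)\langle F\rangle=O_\lambda(A\lambda^{-8})$ there is $W\in\cA(A)$ with $\cL W-F\in\cA(A\lambda^{-8})$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases take $t=\frac12\Pi F$. We are left with $\cP h=F'$, where $F'=\frac12(1-\Pi)F$.

(a) Work over one ball, with covector $\xi$, and on a harmonic $l\geq1$; negative harmonics are obtained by conjugation. By (\ref{eq:nabla}) and Taylor's formula at $y$, the operator $\cP$ acts on $h_l$ as
\begin{equation}\label{eq:taylor}
il\nu^2\sigma_0+i\nu\sigma_1+\mathcal E,\qquad \sigma_0=\sigma(y,\xi(y)),\quad \sigma_1=d\sigma_{(y,\xi(y))}(lX,D).
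\end{equation}
The remainder $\mathcal E$ is a sum of terms $O_\lambda(\lambda)X_\alpha X_\beta$, $O_\lambda(1)X_\alpha D_\beta$ and $O_\lambda(1)$, so it multiplies weights by at most $\lambda$. The part of $\sigma_1$ going from the kernel of $\sigma_0$ to its cokernel is $p(lX,D)$. By Lemma~\ref{lem:osc} there is therefore $k$, of weight $A/\nu$ and with values in $\ker\sigma_0$, such that $F'_l-i\nu\sigma_1k$ takes values in the image of $\sigma_0$. Write this difference as $il\nu^2\sigma_0k'$, with $k'$ of weight $A/\nu^2$. Then $h_l=k+k'$ leaves the error $i\nu\sigma_1k'+\mathcal Eh_l$, of weight $A\lambda/\nu$. Repeat finitely many times.

(b) By (a) we may assume $F'\in\cM(A)$, and we may discard its mean. Its Fourier coefficients in $\theta$ satisfy $\hat F'_k=O_\lambda\big(A(1+|k|/R)^{-j}\big)$ for every $j$, so we may also discard the modes with $|k|>R^2$. By Lemma~\ref{lem:lattice},
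$$
h=\sum_{0<|k|\leq R^2}(i\kappa)^{-1}\sigma(x,Gk)^{-1}\hat F'_k(x)\,e^{i\theta\cdot Gk}
$$
belongs to $\cM(A\kappa^{-1}\lambda^{1/4}R^n)\subset\cM(A\lambda/\nu)$. The part of $\cP$ containing $\kappa\partial_\theta$ reproduces the remaining modes, and the rest of $\cP h$ is in $\cM(A\lambda^2/\nu)$.
\end{proof}

The only obstruction left is the mean. The next lemma provides the packets that remove it.
\begin{lemma}\label{lem:packet}
There are profiles $H_i\in\cW_0(\nu^{-4})$, supported in $\Delta_i$, with $\cL H_i\in\cW_0(\lambda^{-K})$ and $\cN H_i\in\cW(1)$. For every function $b=O_\lambda(A)$, the profiles $Q_i=(\cN H_i)^T\cN H_i$ satisfy
\begin{equation}\label{eq:mean}
\langle b(y)Q_i\rangle=R^{-n}\big(b\,\gamma_i\,\xi_i^2+O_\lambda(A\lambda^{-9})\big),
\end{equation}
where $\gamma_i=O_\lambda(1)$ is independent of $b$ and $\gamma_i\geq C^{-1}$.
\end{lemma}
\begin{proof}
Omit the index $i$. Let $h',h''$ be the basis of $\ker\sigma_0$ and $\Omega(y,X)$ the function given by Lemma~\ref{lem:osc}. Put $k=\Omega\,(h'-ih'')$ and $h^0=\mathrm{Re}(e^{i\varphi}k)$. Then $\sigma_0k=0$ and $\sigma_1k$ takes values in the image of $\sigma_0$. By (\ref{eq:taylor}), adding to $h^0$ an element of $\cW_0(1/\nu)$ brings its image under $\cP$ into $\cW_0(\lambda)$. Lemma~\ref{lem:lin}(a) then gives $h\in h^0+\cW_0(\lambda/\nu)$ with $\cP h\in\cW_0(\lambda^{-K})$. Set $H=(\nu^{-4}h,0)$. By (\ref{eq:nabla}), modulo $\cW(\lambda/\nu)$,
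$$
\cN H\equiv-B(\xi\odot h^0)\otimes\xi,\qquad Q\equiv|B(\xi\odot h^0)|^2\xi^2 .
$$
Replacing $y$ by $x=y+X/\nu$ in $b,\xi,h',h''$ and $\Omega$ causes errors that carry a further factor $\lambda/\nu$. Since $d\theta=R^{-n}dX$ and $\|\Omega\|_{L^2}=1$, averaging gives (\ref{eq:mean}) with
$$
\gamma=\frac{|B(\xi\odot h')|^2+|B(\xi\odot h'')|^2}{2\,\mathrm{vol}(\bT_G)}.
$$
This is bounded below by (G4) and compactness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We first note that for every $F\in\cA(A)$ there are $b_i'=O_\lambda(\lambda A)$ and $W'\in\cA(\lambda A)$ such that
\begin{equation}\label{eq:inverse}
\textstyle\sum_ib_i'(y)Q_i+\cL W'-F\in\cA(A\lambda^{-7}).
\end{equation}
Indeed the $(1-\Pi)\xi_i^2$ span $\cH^\perp$ and $R^n\leq\lambda$, so we can choose the $b_i'$ with $R^{-n}\sum b_i'\gamma_i\xi_i^2-\langle F\rangle\in\cH$. By (\ref{eq:mean}), Lemma~\ref{lem:lin}(b) applies to $F-\sum b_i'(y)Q_i$ with the weight $\lambda A$.

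Take $\psi=O_{1/r}(1)$ with $0\leq\psi\leq1$, $\psi=0$ on $\frac12\bB$ and $\psi=1$ outside $\frac23\bB$. Since $r^{-1}\log\lambda\leq\lambda$, the function
$$
a=\lambda^{1-N/2-K\psi}
$$
is a weight. We have $e\in\cM(a^2\lambda^{-2})$ and, as $N\geq100$, $\nu^4a\leq\lambda^{-9}$. We look for a profile
$$
U=\textstyle\sum_i\sqrt{b_i(y)}\,H_i+W,\qquad b_i=O_\lambda(a^2),\quad b_i\geq C^{-1}a^2,\quad W\in\cA(a^2).
$$
The $H_i$ have disjoint supports and $\nabla$ does not differentiate $b_i(y)$. So the value of (\ref{eq:LN}) at $U$ is, up to the term $\sum\sqrt{b_i}\,\cL H_i\in\cA(\lambda^{-K})$,
$$
\Psi(b,W)=\textstyle\sum_ib_i(y)Q_i+\cL W+\cQ(b,W),
$$
where
$$
\cQ(b,W)=2\textstyle\sum_i\sqrt{b_i(y)}\,\sym\big((\cN H_i)^T\cN W\big)+(\cN W)^T\cN W.
$$
Since $\cN$ multiplies weights by at most $\nu^4$, we have $\cQ\in\cA(a^2\lambda^{-9})$. For the same reason, if $b$ and $W$ are changed by terms of weight $\delta a^2$, with $\delta\leq\lambda^{-1}$, then $\sqrt{b_i}$ changes by $O_\lambda(\delta a)$ and $\cQ$ changes by an element of $\cA(\delta a^2\lambda^{-9})$.

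Start with $b_i=a^2\beta_i/\gamma_i$. By Lemma~\ref{lem:choice} and (\ref{eq:mean}), Lemma~\ref{lem:lin}(b) applies to $-\sum b_i(y)Q_i$. It yields $W\in\cA(a^2)$ with $e-\Psi(b,W)\in\cA(a^2\lambda^{-2})$. Suppose now that $F=e-\Psi(b,W)\in\cA(a^2\lambda^{-j})$ for some $j\geq2$. Add to $(b,W)$ the pair $(b',W')$ of (\ref{eq:inverse}), which has weight $a^2\lambda^{1-j}$. For large $\lambda$ the lower bound on $b_i$ survives, and the new error is in $\cA(a^2\lambda^{-j-7})$. After a bounded number of steps the error is in $\cA(\lambda^{-K})$.

The final $U$ lies in $\cA(\nu^{-4}a)$. Returning to the unknowns $(h,s)$ and evaluating, we get $V=O_{\nu^2}(\nu^{-2}a)$ with $|\Phi(V)-e|\leq C\lambda^{-K}$ on $\frac34\bB$. Outside $\frac23\bB$ we have $e=0$ and $V=O_{\lambda^{20}}(\lambda^{-K-50})$. So $V$ can be cut off there without affecting the estimates.
\end{proof}

\section{Openness of $\cD$ over supple maps}\label{sec:open}
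In the next theorem $M$ is a compact subset of a translation manifold, each point of $M$ is the center of an embedded Euclidean ball of radius $2r_0$, and $M_\varrho$ is the closed $\varrho$-neighborhood of $M$.
\begin{theorem}\label{thm:pert}
Fix a compact set $\cK$ of supple jets, a sequence of numbers $(C_j)$, an integer $d$ and $r_0,\eta>0$. There are $k$ and $\delta>0$, depending only on these data, with the following property. Let $f$ be defined on $M_{r_0}$, with jets in $\cK$ and $\|\fa_f\|_j\leq C_j$ for all $j$. Then for every smooth $e:M_{r_0}\to\Sym$ with $\|e\|_k\leq\delta$ there is a smooth $V$ on $M_{r_0/2}$ such that $\|V\|_d\leq\eta$, the map $f_V$ is supple, and
$$
\cD(f_V)=\cD(f)+\epsilon^2e.
$$
\end{theorem}
\begin{proof}
We may assume that $d\geq4$. We may also take $\eta\leq1$ so small that, whenever $\|V\|_4\leq\eta$, Lemma~\ref{lem:base} applies, $\|\fa_{f_V}\|_2$ is bounded by a fixed constant, and the jets of $f_V$ stay in a fixed compact set of supple jets. There is $J=J(n)$ such that any family of balls of small radius $r$ with $r/4$-separated centers splits into $J$ subfamilies of disjoint balls. Put
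$$
A=20^J,\qquad N_0=100Ad,\qquad k(N)=3A(N+3).
$$
Say that $V$ has {\em type} $(\lambda,N)$ if $\|V\|_{4N}\leq\lambda^{2N}$ and $\|e-\Phi_f(V)\|_0\leq\lambda^{-N-1}$. Throughout, $\|e\|_0\leq1$.

\smallskip
{\em Claim. For each integer $N\geq N_0$ there is $\Lambda(N)$, depending only on $N$ and the fixed data, with the following property. Let $V$ have type $(\lambda,N)$ on $M_\varrho$, with $\|V\|_d\leq\eta/2$ and $\lambda\geq\max\{\Lambda(N),\|e\|_{k(N)}\}$. Then on $M_{\varrho-2\lambda^{-1/2}}$ there is $V'$ which has both types $(\lambda^{3A},N)$ and $(\lambda^{3A},N+1)$, and $\|V'-V\|_j\leq\lambda^{-1}$ for $j\leq N/(4A)$.}

\smallskip
Mollify $V$ and $e$ at scale $1/\lambda$, with a kernel supported in the unit ball whose moments of orders $1,\dots,k(N)$ vanish. The results $V_0$ and $\tilde e$ satisfy
$$
\|V_0-V\|_j\leq C\lambda^{j-2N}\quad(j\leq4N),\qquad \|\tilde e-e\|_0\leq C\lambda^{1-k(N)},
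$$
and both $j^3V_0$ and $\tilde e$ are $O_\lambda(1)$. Hence $e'=\tilde e-\Phi_f(V_0)$ is $O_\lambda(1)$ and $|e'|\leq C\lambda^{-N-1}$. Interpolating on balls of radius $1/\lambda$ between the $C^0$ norm and a norm of sufficiently high order, we get $e'=O_\lambda(\lambda^{-N})$. All constants depend only on $N$ and the fixed data.

Let $r=\lambda^{-1/2}$ and take a maximal $r/4$-separated subset of $M_{\varrho-2r}$. A partition of unity gives $e'=e_1+\dots+e_J$ on $M_{\varrho-2r}$, where each $e_i=O_\lambda(\lambda^{-N})$ is supported in the concentric halves of disjoint balls of radius $r$. Put $\lambda_i=\lambda^{20^i}$. Suppose that $V_{i-1}$ has been defined, with $j^3V_{i-1}=O_{\lambda_{i-1}}(1)$ and $\|V_{i-1}\|_4\leq\eta$. By Lemma~\ref{lem:base}, Proposition~\ref{prop:local} applies to $f_{V_{i-1}}$ and $e_i$ on each ball of the $i$-th family, with parameter $\lambda_{i-1}$, $c=1/(2A)$, exponent $N/20^{i-1}$ and $K=k(N)$. Let $W_i$ be the sum of the solutions and $V_i=V_{i-1}+\mathsf GW_i$. Then
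$$
V_i-V_{i-1}=O_{\lambda_i}(\lambda^{-N/2}),\qquad \|\Phi_f(V_i)-\Phi_f(V_{i-1})-e_i\|_0\leq C\lambda^{-k(N)}.
$$
As $\lambda_i\leq\lambda^A$ and $N\geq N_0$, the induction continues when $\lambda$ is large. For $V'=V_J$ we obtain
$$
\|e-\Phi_f(V')\|_0\leq C\lambda^{1-k(N)},\qquad V'=O_{\lambda^A}(1),
$$
and $\|V'-V\|_j\leq C\lambda^{Aj-N/2}$ for $j\leq4N$. For large $\lambda$ these bounds imply the Claim.

Now take $\lambda_*\geq\Lambda(N_0)$ large, $k=k(N_0)$ and $\delta=\lambda_*^{-N_0-1}$. Then $V=0$ has type $(\lambda_*,N_0)$. Apply the Claim repeatedly. Pass from $N$ to $N+1$ whenever the new $\lambda$ is at least $\max\{\Lambda(N+1),\|e\|_{k(N+1)}\}$, and keep $N$ otherwise. If $\lambda_*$ is large, the sum of the successive $\lambda^{-1}$ is less than $\eta/2$ and the sum of the $2\lambda^{-1/2}$ is less than $r_0/2$, so the process never stops. Since $\lambda\to\infty$, also $N\to\infty$. Hence the iterates converge in every $C^j$ norm on $M_{r_0/2}$, and the limit solves $\Phi_f(V)=e$.
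\end{proof}

\begin{corollary}\label{cor:open}
Let $M$ be a compact submanifold of codimension zero, possibly with boundary, of a translation manifold. The supple maps form an open subset of $C^\infty(M,\R^{s_n})$, over which $\cD_{M,s_n}$ is open.
\end{corollary}
\begin{proof}
The first assertion follows from Lemma~\ref{lem:choice}. For the second, extend a supple map to a small neighborhood of $M$, extend the perturbation $e$ of its metric by a continuous linear extension operator~\cite{See64}, and use Theorem~\ref{thm:pert} with $\epsilon=1$.
\end{proof}

\section{Existence of a periodic supple model}\label{sec:model}
In this section $n\geq30$ and $x\in\bT^n=\R^n/2\pi\bZ^n$. We first write down a field of subspaces $\cH^*_x\subset\Sym$ with supple jets. Then we realize it as a limit of spaces of Hessians.

Give names to thirty of the $n$ components of a covector $\xi$:
$$
z_1,z_2;\qquad o_i,\ t_i,\ m_i,\ m_i'\quad(i=1,2,3);\qquad a_j,\ b_j,\ b_j',\ y_j\quad(j=1,\dots,4).
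$$
The index $j$ is read modulo $4$. The coordinate of $\bT^n$ corresponding to a component $v$ is $x_v$. The $n-8$ components other than the $z$'s, $o$'s and $t$'s, named or not, are called {\em leaves}. A quadratic form $\Lambda(\xi)$ is regarded as the linear functional on $\Sym$ that sends $\xi^2$ to $\Lambda(\xi)$; it then sends $\xi\odot h$ to $\frac12d\Lambda_\xi(h)$.

Consider the $n-2$ monomials
\begin{equation}\label{eq:mono}
o_1o_2,\ o_2o_3,\ o_3o_1;\qquad t_2t_3,\ t_3t_1,\ t_1t_2;\qquad o_2a_j;\qquad o_1v,
\end{equation}
where $v$ runs over the leaves other than the $a_j$. Set $z^{(1)}=z^{(2)}=z_2$, $z^{(3)}=z^{(4)}=z_1$ and $A_j=a_j(b_j+b_j')$. Consider also the eight monomials
\begin{equation}\label{eq:aux}
b_jz^{(j)},\qquad b_j'z^{(j)}
\end{equation}
and the three forms
\begin{align*}
\Lambda_1&=a_1z_1+a_2z_2+A_1-A_2+A_4+m_1m_1',\\
\Lambda_2&=a_4z_1+a_3z_2+A_2+A_3-A_4+m_2m_2',\\
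\Lambda_3&=y_1t_1+y_2t_2+y_3t_3+y_4z_1+m_3m_3'.
\end{align*}
These $n+9$ forms are independent. Let $\cH^0\subset\Sym$ be their common kernel.

\begin{lemma}\label{lem:squares}
$\cH^0$ has a basis $\ell_1^2,\dots,\ell_I^2$, $I=q-n-9$, where the $\ell_i$ are integer covectors and include all the $dx_v$.
\end{lemma}
\begin{proof}
The monomials $vv'$ other than (\ref{eq:mono}), (\ref{eq:aux}) and the $m_im_i'$ are linear coordinates on $\cH^0$. We attach a covector to each. To $v^2$ attach $dx_v$. If $v\neq v'$ and $vv'$ occurs in no $\Lambda_i$, attach $dx_v+dx_{v'}$. Otherwise let $k_i$ be its coefficient in $\Lambda_i$ and attach
$$
dx_v+dx_{v'}+\textstyle\sum_{i=1}^3(dx_{m_i}-k_i\,dx_{m_i'}).
$$
All $n+9$ forms vanish on these covectors. In the order just given, the coordinates of their squares form a triangular matrix with unit diagonal.
\end{proof}

To the $I$ linear phases $\ell_i\cdot x$ we add the eight phases
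\begin{equation}\label{eq:phases}
x_{b_j}+x_{z^{(j)}}+\cos x_{a_j},\qquad x_{b_j'}+x_{z^{(j)}}+\sin x_{a_j},
\end{equation}
and we denote the whole list by $\phi_1,\dots,\phi_{q-n-1}$. The squares $d\phi_i^2$ are independent at every $x$, because the monomials (\ref{eq:aux}) vanish on $\cH^0$ and are dual to the eight new squares. Let $\cH'_x$ be their span. Put
$$
P_{j+1}=a_{j+1}+b_j\sin x_{a_j}-b_j'\cos x_{a_j},
$$
\begin{align*}
\tilde\Lambda_1&=P_1z_1+P_2z_2+A_1-A_2+A_4+m_1m_1',\\
\tilde\Lambda_2&=P_4z_1+P_3z_2+A_2+A_3-A_4+m_2m_2'.
\end{align*}
These two forms differ from $\Lambda_1,\Lambda_2$ by combinations of (\ref{eq:aux}), and substitution shows that they vanish on the differentials of (\ref{eq:phases}). Counting dimensions, the $n+1$ forms
\begin{equation}\label{eq:ann}
\hbox{(\ref{eq:mono})},\quad\tilde\Lambda_1,\quad\tilde\Lambda_2,\quad\Lambda_3
\end{equation}
are a basis of the annihilator of $\cH'_x$.

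The last direction comes from three resonant waves, a device familiar from~\cite{Sve92}. Let $x_t=(x_{t_1},x_{t_2},x_{t_3})$, let $k_1,k_2,k_3$ be the cyclic permutations of $(1,2,-3)$, and put
$$
w=\cos(k_1\cdot x_t)+\cos(k_2\cdot x_t)+\cos(k_3\cdot x_t).
$$
Let $\pi:\Sym\to\R^3$ be given by the forms $(t_2t_3,t_3t_1,t_1t_2)$. The vectors $\pi(k_i^2)$ are the cyclic permutations of $(-6,-3,2)$, so they are independent. The three cosines have no common zero, because $k_1+k_2+k_3=0$. Hence $\pi(\partial^2w)$ never vanishes, while the other forms in (\ref{eq:ann}) vanish on $\partial^2w$. Therefore
$$
\cH^*_x=\cH'_x\oplus\R\,\partial^2w(x)
$$
has codimension $n$. Let $\Pi^*(x)$ be the orthogonal projection on it. We will use repeatedly that
\begin{equation}\label{eq:triangle}
h\mapsto(t_2h_3+t_3h_2,\ t_3h_1+t_1h_3,\ t_1h_2+t_2h_1)
\end{equation}
is an automorphism of $\R^3$ when $t_1t_2t_3\neq0$.

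\begin{lemma}\label{lem:supple}
If $\ker B\cap\cH^*_x=\cH'_x$, the jet $(\Pi^*(x),\partial\Pi^*(x),B)$ is supple.
\end{lemma}
\begin{proof}
The map
$$
\hat\sigma:\R^n\oplus\R\to\Sym/\cH'_x,\qquad (h,\zeta)\mapsto\xi\odot h-\zeta\,\partial^2w,
$$
is block triangular with diagonal blocks $\sigma$ and $-1$, so we can study it in place of $\sigma$. Write it by means of the forms (\ref{eq:ann}). It is again block triangular, now with three diagonal blocks.
\begin{enumerate}
\item The monomials containing an $o_i$ involve only the $o$-components and the leaf components of $h$. By (\ref{eq:triangle}), this block is invertible if $o_1o_2o_3\neq0$.
\item The forms $\tilde\Lambda_1,\tilde\Lambda_2$ involve in addition $h_{z_1},h_{z_2}$, through the block $\frac12\left(\begin{smallmatrix}P_1&P_2\\P_4&P_3\end{smallmatrix}\right)$.
\item The three forms in $\pi$ and $\Lambda_3$ involve in addition the $t$-components of $h$ and $\zeta$. If $t_1t_2t_3\neq0$, let $\bar h\in\R^3\setminus0$ solve $\pi(t\odot\bar h)=\pi(\partial^2w)$. The block is invertible if moreover $Y=y_1\bar h_1+y_2\bar h_2+y_3\bar h_3\neq0$.
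\end{enumerate}
In particular $\sigma$ is invertible for some $\xi$.

Let $\Sigma=\{P_1=\dots=P_4=0\}$. This is a linear space of codimension four, on which the components other than the $a_j$ are coordinates. Consider its dense open subset where $o_1o_2o_3\,t_1t_2t_3\,y_4\neq0$ and $Y\neq0$. There $\sigma$ has corank two and $p=\left(\begin{smallmatrix}dP_1&dP_2\\dP_4&dP_3\end{smallmatrix}\right)$, so (G1) holds. A kernel vector $(h,\zeta)$ with $h_{z_1}=1$ has zero leaf components and $t$-components $\zeta\bar h$, and it satisfies $\zeta Y+y_4=0$. Thus $\zeta\neq0$, which means $\xi\odot h\in\cH^*_x\setminus\cH'_x$. This is (G4). Next,
$$
\{P_j,P_{j+2}\}=0,\qquad \{P_j,P_{j+1}\}=\omega_j:=b_j\cos x_{a_j}+b_j'\sin x_{a_j},
$$
so $\mathsf r=\diag(\omega_1,-\omega_3)$ and $\mathsf c=\diag(-\omega_4,\omega_2)$. For every $x$ the $\omega_j$ are independent linear forms on $\Sigma$. Hence (G2) and (G3) hold when $(b,b')$ lies in the non-empty open set $\mathcal O=\{0<-\omega_2\omega_4<-\omega_1\omega_3\}$.

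Suppose that the squares of these Gaussian covectors generate a proper convex cone modulo $\cH^*_x$. Then some non-trivial combination $\Lambda$ of the forms (\ref{eq:ann}) is non-negative on them. By continuity, $\Lambda|_\Sigma\geq0$ for $(b,b')\in\mathcal O$ and for all values of the other coordinates. But $\Lambda|_\Sigma$ has degree at most one in each of those other coordinates, so it does not depend on them. On $\Sigma$ we have $o_2a_{j+1}=o_2(b_j'\cos x_{a_j}-b_j\sin x_{a_j})$. Thus each form in (\ref{eq:ann}), restricted to $\Sigma$, contains a monomial involving an $o$, a $t$ or an $m$ that occurs in none of the others. So all coefficients of $\Lambda$ vanish, a contradiction.
\end{proof}

Let $u:\bT^n\to\R^{q-n}$ have components with pointwise independent Hessians. We denote by $\Pi_u$ the projection on their span, and by $(\partial^2u)^+$ the pseudo-inverse of $v\mapsto v\cdot\partial^2u$.
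\begin{proposition}\label{prop:model}
For small $\eta>0$ there are such a map $u=u_\eta$, a map $h_\eta:\bT^n\to\R^n$, a constant $G_\eta\in\Sym$ and a number $\epsilon_\eta\in(0,1)$ such that, in $C^\infty(\bT^n)$ as $\eta\to0$,
$$
\epsilon_\eta^{-2}\big(\cD(u)+2\sym\partial h_\eta-G_\eta\big)\to0,\qquad \Pi_u\to\Pi^*,\qquad \epsilon_\eta(\partial^2u)^+\to B^*,
$$
where $\ker B^*(x)\cap\cH^*_x=\cH'_x$ for all $x$.
\end{proposition}
\begin{proof}
Write $\equiv$ for equality modulo constants and tensors $\sym\partial h$ with $h$ periodic. To {\em twist} a component $z$ of a map, with radius $r$ and integer covector $\ell$, is to replace it by the two components of $re^{i\vartheta}$, where $\vartheta=\ell\cdot x+z/r$. We have
\begin{equation}\label{eq:twist}
\cD(re^{i\vartheta})=(r\ell+dz)^2\equiv dz^2,\qquad \partial^2(re^{i\vartheta})=e^{i\vartheta}(-r\,d\vartheta^2+i\,\partial^2z).
\end{equation}
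Put $\epsilon=\epsilon_\eta=\eta^{I+1}$ and start with the single function $\epsilon w$. For $i=1,\dots,I$, twist the last component present, with radius $\eta^{I+1-i}$ and covector $\ell_i$. When $\ell_i=dx_{a_j}$, twist at once, with the same radius, both new components: the cosine with covector $dx_{b_j}+dx_{z^{(j)}}$, and the sine with covector $dx_{b_j'}+dx_{z^{(j)}}$.

We end with a map $u$ into $\R^{q-n}$. Before stage $i$, all components are $O(\eta^{I+2-i})$ in $C^\infty$. Hence the angles $\vartheta$ converge in $C^\infty$ to the phases $\phi_i$. Let $r_i\geq\epsilon/\eta$ be the radius of the twist corresponding to $\phi_i$. By (\ref{eq:twist}), $\cD(u)\equiv\epsilon^2dw^2$, and the list of the Hessians of the components of $u$ is
\begin{equation}\label{eq:hess}
\mathsf O(x)\,\big(\epsilon(\partial^2w+o(1)),\ -r_1(d\phi_1^2+o(1)),\ -r_2(d\phi_2^2+o(1)),\dots\big)^T.
\end{equation}
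Here $o(1)$ is meant in $C^\infty$. The orthogonal matrix $\mathsf O$ is a product of permutations and of rotations by the angles $\vartheta$, so it converges in $C^\infty$.

It follows that the Hessians are independent and that $\Pi_u\to\Pi^*$. Since $\epsilon/r_i\to0$, it also follows that $\epsilon(\partial^2u)^+\to B^*$, where $B^*s$ is the first column of $\lim\mathsf O$ multiplied by the coefficient of $\partial^2w$ in $\Pi^*s$. This $B^*$ has the required kernel.

It remains to remove $\epsilon^2dw^2$. The non-zero frequencies of $dw^2$ have the form $\pm k_i\pm k_j$, and none of their three components vanishes. By (\ref{eq:triangle}), $dw^2\equiv2s_0$, where $s_0$ is a combination of the $dx_{t_i}^2$ with smooth coefficients. As $s_0\in\cH'$, the map $U=\epsilon(\partial^2u)^+s_0$ tends to zero in $C^\infty$, and
$$
\cD(u+\epsilon U)\equiv\cD(u)-2\epsilon\,U\cdot\partial^2u+\epsilon^2\cD(U)\equiv2\epsilon^2(s_0-\Pi_us_0)+\epsilon^2\cD(U).
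$$
The last expression is $o(\epsilon^2)$. Finally replace $u$ by $u+\epsilon U$. The Hessians change by $o(\epsilon)$, so (\ref{eq:hess}) and its consequences remain true.
\end{proof}

\section{Isometries in the Janet dimension}\label{sec:main}
Let $M$ be $\bT^n$ or a compact connected parallelizable manifold with non-empty boundary. In the first case $\widehat M=M$ is a translation manifold. In the second, let $\widehat M$ be $M$ with an open collar attached. An open parallelizable $n$-manifold immerses in $\R^n$~\cite{Hir61}, and such an immersion makes $\widehat M$ a translation manifold. In both cases, if the coordinates are multiplied by a positive integer $L$, every $2\pi\bZ^n$-periodic function of the new coordinates is well defined on $\widehat M$.

We use the following consequence of Nash's $C^1$ theorem~\cite{Nas54}. If $q\geq2n+1$, a strictly short map of a compact Riemannian $n$-manifold into $\R^q$ can be uniformly approximated by smooth embeddings whose induced metrics are arbitrarily $C^0$-close to the given one.

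\begin{theorem}\label{thm:main}
Let $n\geq30$, let $M$ be as above and let $g$ be a smooth metric on $M$. Every strictly short map $f_0:M\to\R^{s_n}$ is a uniform limit of smooth supple embeddings that induce $g$.
\end{theorem}
\begin{proof}
Extend $g$ and $f_0$ to a compact manifold $M'\subset\widehat M$ which is a neighborhood of $M$ and on which $f_0$ is still strictly short. We choose three parameters in this order: $\eta$ small, $\tau$ small, $L$ large.

Take $u,h_\eta,G_\eta,\epsilon_\eta$ from Proposition~\ref{prop:model}. For small $\tau$, the map $f_0$ is strictly short for $g-\tau^2G_\eta$. So there is a smooth embedding $F:M'\to\R^q$ with
$$
\|F-f_0\|_0\leq\tau,\qquad \|\cD(F)+\tau^2G_\eta-g\|_0\leq\tau^3,\qquad \tfrac12g\leq\cD(F)\leq2g.
$$
Its normal bundle is stably trivial and has rank $q-n>n$, so it is trivial. Let $E$ be an orthonormal normal frame, seen as a $q\times(q-n)$ matrix. The values of $(dF,T_F,E)$ lie in a compact set that depends only on $g$.

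Denote the original coordinates by $\bar x$. In the coordinates $x=L\bar x$ define
$$
f(x)=L\,F(\bar x)+\tau E(\bar x)u(x)+\tau^2T_F(\bar x)h_\eta(x),
$$
and attach to $f$ the number $\epsilon=\tau\epsilon_\eta$. Here $g,dF,T_F$ keep denoting the matrices computed in the coordinates $\bar x$. In the next formulas the errors are measured in any $C^k$ norm in $x$. The constants in $O(1/L)$ may depend on all earlier choices. Those in the other errors may depend on $\eta$, but not on $\tau$, $F$ or $E$.

All $x$-derivatives of $g,dF,T_F,E$ of positive order are $O(1/L)$. Hence
$$
df=dF+\tau E\,du+\tau^2T_F\,dh_\eta+O(1/L).
$$
Since $E^TdF=0$, $E^TT_F=0$ and $dF^TT_F=1$, we get
\begin{align*}
\cD(f)&=g+\tau^2\big(\cD(u)+2\sym\partial h_\eta-G_\eta\big)+O(\tau^3)+O(1/L),\\
\tau^{-1}\II_fv&=(E^Tv)\cdot\partial^2u+\big(O(\tau)+O(1/L)\big)v.
\end{align*}
Thus $f$ is an immersion of full 2-rank. On matrices of constant rank, the pseudo-inverse and the projection on the image are smooth functions. Therefore
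$$
\Pi_f=\Pi_u+O(\tau)+O(1/L),\qquad B_f=E\,\epsilon_\eta(\partial^2u)^++O(\tau)+O(1/L).
$$

Put $e=\epsilon^{-2}(g-\cD(f))$. By Proposition~\ref{prop:model} and a diagonal choice, there is a sequence of parameters $(\eta,\tau,L)\to(0,0,\infty)$ along which
$$
e,\quad \Pi_f-\Pi^*,\quad B_f-EB^*,\quad f-LF,\quad \partial_x(dF),\quad \partial_xE
$$
tend to zero in every $C^k$ norm. In each term of the sequence $L$ may be taken as large as we wish. The coefficients $\fa_f$ are then bounded in every $C^k$ norm. The jets of $f$ approach the compact set of the jets $(\Pi^*(x),\partial\Pi^*(x),E_0B^*(x))$, where $x\in\bT^n$ and $E_0:\R^{q-n}\to\R^q$ is a linear isometry. These are supple by Lemma~\ref{lem:supple}, and so are the jets in a compact neighborhood $\cK$ of them.

Apply Theorem~\ref{thm:pert} in the coordinates $x$, with $r_0=1$. Its constants $k$ and $\delta$ are the same along the sequence. So for all late terms there is a smooth $V$ near $M$ with $\|V\|_1\leq1$, $f_V$ supple and $\cD(f_V)=g$. The map
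$$
\hat f(\bar x)=L^{-1}f_V(L\bar x)
$$
is then a supple isometric immersion of $(M,g)$. As $\|f_V-f\|_1\leq C\epsilon\to0$, we have eventually $|\hat f-F|\leq1/L$ and $|d\hat f-dF|_g\leq1/4$. In particular $\hat f\to f_0$ uniformly.

It remains to check injectivity. The bound on $d\hat f-dF$ shows that $\hat f$ separates distinct points with $|F(\bar x)-F(\bar x')|\geq\frac12\mathrm{dist}_g(\bar x,\bar x')$. The other pairs stay away from the diagonal, because $\cD(F)\geq\frac12g$. Since $F$ is an embedding, on these pairs $|F(\bar x)-F(\bar x')|$ has a positive lower bound independent of $L$. So $\hat f$ separates them too, provided $L$ was chosen large enough.
\end{proof}

\begin{corollary}
Let $n\geq30$ and let $M$ be as above. The least $q$ such that every smooth metric on $M$ is induced by a smooth map into $\R^q$ is $n(n+1)/2$. In that dimension the map can be taken to be an embedding into an arbitrarily small ball.
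\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} to a constant map. The lower bound is the classical count of~\cite{GR70}. The $k$-jet of $\cD(f)$ at a point is a polynomial function of the $(k+1)$-jet of $f$. If $q<s_n$, then $q\binom{n+k+1}{n}<s_n\binom{n+k}{n}$ for large $k$, so almost no $k$-jet of a metric is attained.
\end{proof}

\begin{example}
For $n\geq30$, every smoothly embedded closed $n$-ball in a Riemannian $n$-manifold, however large, embeds isometrically in $\R^{s_n}$. So does the complement of an arbitrarily small open ball in a closed connected stably parallelizable $n$-manifold, such as a sphere or a compact connected Lie group, with any metric.
\end{example}

\begin{remark}\label{rm:end}
The number $30$ counts the named variables of Section~\ref{sec:model} and has not been optimized. The hypothesis on $M$ is used in an essential way: the phases of the model require $n$ pointwise independent closed 1-forms, and the only closed connected manifolds that carry them are tori. We do not know whether every closed Riemannian manifold of large dimension $n$ embeds smoothly and isometrically in $\R^{s_n}$.
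\end{remark}

\end{document}
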